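\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\udimm}{\overline{dim}_M}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{Gr}
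\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Level sets of Weierstrass functions in almost every base]{Level sets and Hausdorff measure of Weierstrass functions in almost every base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Weierstrass function $\sum_k b^{-\alpha k}\cos(2\pi b^kx+\theta_k)$ has a jointly continuous local time, for all $0<\alpha<1$ and all phases, whenever the real base $b>1$ lies outside an explicit set of Hausdorff dimension zero. The bases covered include $e$, $\pi$, and the rationals. It follows that the graph has positive and finite $(2-\alpha)$-dimensional Hausdorff measure. Every level set has finite $(1-\alpha)$-dimensional measure, and this measure is positive for all levels in the range outside a set of dimension less than one.
\end{abstract}

\maketitle

\section{Introduction}

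A function that oscillates by about $r^\alpha$ on every interval of length $r$ visits an average level in about $r^{\alpha-1}$ such intervals. One therefore expects its level sets to have dimension $1-\alpha$ and its graph to have dimension $2-\alpha$. To justify this, one has to show that the function does not favour some levels over others. The natural way to express that is through the \emph{occupation measure} $f_*(\LL^1|_I)$ of $f$ on an interval $I$, where $\LL^1$ is the Lebesgue measure. If this measure is absolutely continuous, its density $y\mapsto\varrho_f(y,I)$ is called the \emph{local time}; see \cite{GH} for background.

Anttila, B\'ar\'any, and K\"aenm\"aki \cite{ABK} used occupation measures to confirm the expected size of level sets for typical H\"older functions.

\begin{theorem}[Anttila--B\'ar\'any--K\"aenm\"aki]
A prevalent $\alpha$-H\"older function $f$ on $[0,1]$ satisfies $\dimh f^{-1}(\{y\})=1-\alpha$ for a set of $y$ of positive Lebesgue measure. If $\alpha<\frac12$, it also satisfies $\udimm f^{-1}(\{y\})\le1-\alpha$ for every $y$.
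\end{theorem}

The restriction $\alpha<\frac12$ comes from proving continuity of the local time by a Sobolev embedding. Their motivation was the family of Weierstrass-type functions. They conjectured that, for an integer base, $\alpha<\frac12$, and a prevalent generator, all level sets have upper Minkowski dimension at most $1-\alpha$, and almost all nonempty level sets have Hausdorff dimension $1-\alpha$. Buczolich, K\"aenm\"aki, and Maga \cite{BKM} later constructed the probe spaces needed for this family and obtained square integrable local times for prevalent generators.

Prevalence gives no information about any particular function. Here we study the classical example itself,
\begin{equation}\label{eq:W}
  W(x)=\sum_{k=0}^\infty b^{-\alpha k}\cos(2\pi b^kx+\theta_k),\qquad b>1,\quad 0<\alpha<1,\quad\theta_k\in\R .
\end{equation}
The equality $\dimh\graph(W)=2-\alpha$ was proved by Hunt \cite{Hunt} for random phases, and by Shen \cite{Shen} for integer bases and zero phases, following \cite{BBR}; see also \cite{RenShen}. For real bases it is a recent result of Iuzhakov, and Liu \cite{Liu1} has treated analytic generators; we refer to \cite{Liu1} for this history. The two results closest to ours are due to Liu \cite{Liu2} and to Selmi and Yu \cite{SY}.

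\begin{theorem}[Liu, Selmi--Yu]\label{thm:known}
Let $\theta_k=0$ for all $k$.
\begin{enumerate}
\item For all $b>1$, $0<\alpha<1$, and $h<1$, the occupation measure of $W$ on $[0,1]$ gives mass $O(r^h)$ to every interval of length $r$. All level sets have Assouad dimension at most $1-\alpha$.
\item For every integer $b\ge2$ there is $\alpha_b>0$ such that, if $\alpha\le\alpha_b$, then $W$ has a continuous local time and its graph over $[0,1]$ has positive and finite $\HH^{2-\alpha}$-measure. One may take $\alpha_2=1/12000000$.
\end{enumerate}
\end{theorem}

The first statement is proved by entropy methods. It leaves out the endpoint $h=1$, which is what one needs for a bounded local time and for positivity of the Hausdorff measure. The second reaches the endpoint by building on Fourier decay estimates of Leclerc, Sabri, and Sahlsten (see \cite{SY}). It uses the circle map $x\mapsto bx$ and needs $\alpha$ to be small. We reach the endpoint for all $\alpha$, all phases, and all bases outside a set of dimension zero.

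For a nonzero $P\in\Z[X]$, let $\|P\|_1$ be the sum of the absolute values of its coefficients, and put $t(P)=\deg P+\log\|P\|_1$.

\begin{definition}\label{def:type}
A real number $b$ has \emph{subexponential type} if for every $\eps>0$ there is $C_\eps$ such that $|P(b)|\ge\exp(-C_\eps e^{\eps t(P)})$ for all nonzero $P\in\Z[X]$.
\end{definition}

This is a very weak quantitative form of transcendence. The numbers $e$ and $\pi$ satisfy the far stronger bound $|P(b)|\ge\exp(-Ct(P)^3)$; see \cite{NW}. The numbers which are not of subexponential type form a set of Hausdorff dimension zero. Indeed, for some $\eps>0$ and infinitely many integers $T$, such a number lies within $\exp(-e^{\eps T})$ of a root of a polynomial with $t(P)\le T$, and there are only $e^{O(T^2)}$ such roots.

\begin{theorem}[Main Theorem]\label{thm:main}
Suppose that $b>1$ has subexponential type or is rational. Let $W$ be as in \eqref{eq:W}, with any $0<\alpha<1$ and any phases. Let $g\colon[0,1]\to\R$ be Lipschitz and put $f=W+g$. There is a constant $C$, depending only on $\alpha$, $b$, and $\Lip(g)$, such that:
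\begin{enumerate}
\item\label{it:1} $f$ has a local time, the map $(y,x)\mapsto\varrho_f(y,[0,x])$ is continuous, and $\varrho_f(y,I)\le C|I|^{1-\alpha}$ for all $y\in\R$ and all intervals $I\subset[0,1]$;
\item\label{it:2} for every $y\in\R$ and $0<r<1$, the set $f^{-1}(\{y\})$ can be covered by $Cr^{\alpha-1}$ intervals of length $r$, and
\[
  C^{-1}\varrho_f(y,[0,1])\le\HH^{1-\alpha}(f^{-1}(\{y\}))\le C\varrho_f(y,[0,1]);
\]
\item\label{it:3} $0<\HH^{1-\alpha}(f^{-1}(\{y\}))<\infty$ for all $y\in f([0,1])$ outside a compact set $Z$ with $\udimm Z<1$;
\item\label{it:4} $0<\HH^{2-\alpha}(\graph(f))<\infty$.
\end{enumerate}
\end{theorem}

Thus both properties conjectured in \cite{ABK} for a prevalent generator hold for the cosine, at the level of Hausdorff measure and without the restriction $\alpha<\frac12$. Linear functions $g$ give the same information on the slices of $\graph(W)$ in every non-vertical direction. The theorem does not cover algebraic irrational bases, nor transcendental bases that are extremely well approximated by algebraic numbers; see \S\ref{sec:discussion}.

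\subsection{The method}
Our main concern is a transcendental base. In this case the pieces of the graph have no exact self-similarity. Up to precision $2^{-L}$ they have about $2^{cL^2}$ different shapes, rather than the $2^{cL}$ of an integer base. Most shapes have a regular occupation measure, but a level set is so sparse that it might consist of exceptional pieces only. We therefore have to show that exceptional shapes are extremely rare.

Call a piece \emph{biased} if its occupation measure shows almost no cancellation in a given frequency band near a given level. We first prove that very few polynomial perturbations of a function are biased, with an exponent that does not depend on the degree (Proposition \ref{prop:poly}). The cancellation mechanism is inspired by Dolgopyat's method \cite{Dolgopyat}, in the form on trees given by Dyatlov and Jin \cite{DJ}; here it is run along a single level set. An interpolation argument then shows that only $2^{\eps L^2}$ shapes are biased (Proposition \ref{prop:phases}). On the other hand, at suitable scales no shape can recur among $2^{cL^2}$ consecutive pieces (Lemma \ref{lem:dioph}). So biased pieces are too sparse to carry a level set, and this makes the Littlewood--Paley expansion of the occupation measure converge uniformly. Rational bases need only the first of these steps.

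\section{Preliminaries}

We fix $\alpha$ and $b$ throughout. Intervals are closed, and $|J|$ is the length of $J$. The letters $C,c$ denote positive constants which may depend on the parameters fixed so far, but never on the scale or on the function considered.

\subsection{Magnifications}
We magnify the graph so that the smallest relevant scale is one. As in \cite{MW,Liu1,Liu2}, it is convenient to use two-sided series. For a set of wavelengths $\Lambda=\lambda_0b^{\Z}$ with $\lambda_0>0$, let $\MM(\Lambda)$ consist of the functions
\begin{equation}\label{eq:F}
  F(t)=F(0)+\sum_{\lambda\in\Lambda}\lambda^\alpha\re\bigl[z_\lambda(e^{it/\lambda}-1)\bigr],\qquad F(0)\in\R,\quad|z_\lambda|=1 .
\end{equation}
They satisfy $|F(t)-F(t')|\le C|t-t'|^\alpha$ on $\R$. The translate $F(x+\cdot)$ belongs to $\MM(\Lambda)$ and has coefficients $z_\lambda e^{ix/\lambda}$. Let $\MM$ be the union of all $\MM(\Lambda)$, and for integers $n\ge0$ put
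\[
  \MM_n=\{F+g: F\in\MM,\ \Lip(g)\le2^{(\alpha-1)n}\},\qquad
  M_n=\sup_{F\in\MM_n}\LL^1(\{t\in[0,2^n]:|F(t)|\le1\}).
\]
The families $\MM_n$ decrease, and they are invariant under translations and addition of constants. The map $F\mapsto2^{-\alpha m}F(2^m\,\cdot\,)$ takes $\MM_n$ onto $\MM_{n-m}$. We call a continuous function on an interval of length $2^n$ \emph{admissible} if it is within uniform distance one of a member of $\MM_n$. Its restrictions to dyadic subintervals of length at least one are again admissible.

\begin{lemma}\label{lem:count}
Let $F$ be admissible on $I$, where $|I|=2^n$.
\begin{enumerate}
\item For $0\le m\le n$, at most $CM_{n-m}$ dyadic subintervals of $I$ of length $2^m$ meet $\{|F|\le2^{\alpha m}\}$.
\item For $R\ge0$ we have $\int_{I\cap\{|F|\ge R\}}(1+|F|)^{-2}\dd t\le CM_n/(1+R)$.
\end{enumerate}
Moreover, $M_{n+m}\le CM_nM_m$, and the limit $\tau=\lim_n\frac1n\log_2M_n$ exists and lies in $[1-\alpha,1]$.
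\end{lemma}

\begin{proof}
After rescaling, the intervals in (1) become unit intervals on which a fixed member of $\MM_{n-m}$ is bounded by $C$. This gives (1). For (2), note that each set $\{j\le|F|<j+1\}$ has measure at most $CM_n$ in $I$. Submultiplicativity follows from (1), and the limit exists by Fekete's lemma. Finally, a member of $\MM$ maps $[0,2^n]$ into an interval of length $C2^{\alpha n}$, so $c2^{(1-\alpha)n}\le M_n\le2^n$.
\end{proof}

The exponent $\tau$ is analogous to the one studied in \cite{Liu2}. We shall see in \S\ref{sec:final} that $\tau=1-\alpha$. Until then we only use that $\tau>0$.

\subsection{A narrow frequency band}
We write $\hat\psi(\xi)=\int\psi(v)e^{-i\xi v}\dd v$. For $0<\sigma\le1$, a \emph{$\sigma$-packet} is a Schwartz function $\psi$ such that $\hat\psi$ is supported in $[\zeta-\sigma,\zeta+\sigma]$ for some $\zeta$ with $\frac14\le|\zeta|\le1$. Given $\sigma$ and $\psi$, we use the Hilbert norm
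\[
  \|G\|^2=\int_\R|G(v)|^2(1+\sigma|v|)^{-4}\dd v .
\]
For a continuous real function $F$ on an interval $J$, define
\[
  G_{F,J}(v)=\int_J\psi(v-F(t))\dd t,\qquad N(F,J)=\max_{J'\subset J}\|G_{F,J'}\|,
\]
where the maximum is over subintervals. The quantity $N(F,J)$ is increasing in $J$ and subadditive under partitions of $J$. The norms of $\psi(\cdot-u)$ and $\psi'(\cdot-u)$ are at most $C(1+|u|)^{-2}$. Hence, if $\sup_J|F-\tilde F|\le1$, then
\begin{equation}\label{eq:trivial}
  N(F,J)\le C\int_J\frac{\dd t}{(1+|F|)^2},\qquad
  |N(F,J)-N(\tilde F,J)|\le C\sup_J|F-\tilde F|\int_J\frac{\dd t}{(1+|F|)^2}.
\end{equation}
For admissible $F$ this gives $N(F,J)\le|J|^{\tau+o(1)}$. We say that $F$ is \emph{$\eta$-biased} on $J$ if
\[
  N(F,J)\ge|J|^{\tau-\eta}.
\]
The point of the next lemma is that the error is relative to $N(F,J)$, and not to the trivial bound \eqref{eq:trivial}.

\begin{lemma}\label{lem:perturb}
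We have $|G_{F,J}(0)|\le CN(F,J)$. If $V\in C^1(J)$ and $|V|\le1$, then for every $t_J\in J$ and every interval $J'\subset J$,
\[
  \|G_{F+V,J'}-e^{-i\zeta V(t_J)}G_{F,J'}\|\le C_0\bigl(\sigma+|J|\sup_J|V'|\bigr)N(F,J),
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
The translation $T_uG=G(\cdot-u)$ has norm at most $(1+\sigma|u|)^2$. Fix a Schwartz function $k$ with $\hat k=1$ on $[-2,2]$, and put $k_\sigma=\sigma k(\sigma\,\cdot\,)$. Let $G$ be a Schwartz function with spectrum in $[\zeta-\sigma,\zeta+\sigma]$. From $G=G*k$ we get $|G(0)|+\|G'\|\le C\|G\|$. The function $G_0=e^{-i\zeta v}G$ satisfies $T_aG_0-G_0=G_0*(T_ak_\sigma-k_\sigma)$, so Minkowski's inequality gives
\[
  \|T_aG-e^{-i\zeta a}G\|\le C\sigma\|G\|\qquad(|a|\le1).
\]
These constants are absolute. For $J'=[t_0,t_1]$, integration by parts yields
\[
  G_{F+V,J'}=T_{V(t_1)}G_{F,J'}+\int_{t_0}^{t_1}V'(t)\,T_{V(t)}(G_{F,[t_0,t]})'\dd t .
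\]
Since $|V(t_1)-V(t_J)|\le|J|\sup_J|V'|$, the claim follows.
\end{proof}

\subsection{Non-resonant scales}
Given $c_0>0$, call a positive integer $L$ \emph{resonant} if there is a real $y\in[1,2^{c_0L^2}]$ such that
\begin{equation}\label{eq:resonant}
  \dist(yb^j,\Z)\le2^{-\alpha L/4}\qquad\text{for all integers $j\ge0$ with }b^j\le2^{L/5}.
\end{equation}
The next lemma is the only place where Definition \ref{def:type} is used. Its proof combines Pisot's pigeonhole argument (see \cite{Salem}) with the resultant argument behind Gelfond's transcendence criterion \cite{Gelfond}.

\begin{lemma}\label{lem:dioph}
Suppose that $b$ has subexponential type and that $c_0=c_0(\alpha,b)$ is small enough. Then for every $\rho>0$ and every large enough integer $L_0$, there is a non-resonant $L\in[L_0,e^{\rho L_0}]$.
\end{lemma}

\begin{proof}
In this proof $C,c$ depend only on $\alpha$ and $b$. Put $h(P)=\deg P+\log\mathrm{M}(P)$, where $\mathrm M$ is the Mahler measure. Then $h$ is additive under multiplication, and $h\le t\le2h$ because $\mathrm M(P)\le\|P\|_1\le2^{\deg P}\mathrm M(P)$.

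Let $L$ be large and resonant, with $y$ as in \eqref{eq:resonant}. Write
\[
  \delta=2^{-\alpha L/4},\qquad n=\lfloor L/(5\log_2b)\rfloor,\qquad s=\log L+L^{-1}\log y\le c_0L .
\]
For $0\le j\le n$ let $p_j$ be the integer nearest to $yb^j$, so that $0\le p_j\le e^{sL}$. Define a linear form on polynomials of degree at most $n$ by $\Phi(X^j)=p_j$. Then $|\Phi(P)-yP(b)|\le\delta\|P\|_1$.

Call a nonzero $P\in\Z[X]$ a \emph{relation} if $\deg P\le n/2$, $\|P\|_1\le\delta^{-1/2}$, and $\Phi(P)=0$. For a relation, the integers $\Phi(X^jP)$ satisfy
\[
  |\Phi(X^jP)-b\,\Phi(X^{j-1}P)|\le(1+b)\delta^{1/2}<1\qquad(1\le j\le n/2),
\]
so they all vanish. If $D\le n/2$ and $H$ are positive integers with $H^{D-1}\ge e^{2sL}$, then $\Phi$ takes the same value on two polynomials of degree less than $D$ with coefficients in $\{0,\dots,H\}$. Apply this first with $D=\lfloor n/2\rfloor$, $H=\lceil e^{Cs}\rceil$, and then with $D=\lceil Cs\rceil$, $H=\lfloor\delta^{-1/3}\rfloor$. If $c_0$ is small, we obtain relations $P_1$ and $P_2$ with $\log\|P_1\|_1\le Cs$ and $\deg P_2\le Cs$.

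Let $Q$ be their primitive greatest common divisor. Then $\deg Q\le\deg P_2$ and $\mathrm M(Q)\le\mathrm M(P_1)$, so $t(Q)\le Cs$. By B\'ezout's identity, $Q$ is a rational linear combination of the polynomials $X^jP_1$ and $X^jP_2$ with $j\le n/2$. Thus $\Phi(Q)=0$ and, for small $c_0$,
\[
  |Q(b)|\le\delta\|Q\|_1/y\le\delta^{1/2}/y .
\]
Definition \ref{def:type} now gives $cL\le C_\eps e^{C\eps s}$ for every $\eps>0$. For large $L$ this forces $s\ge2\log L$, that is, $\log y\ge sL/2$. Therefore $\log|Q(b)|\le-cLh(Q)$. The polynomial $Q$ is not constant, since $|Q(b)|<1$. By additivity it has an irreducible factor $R_L$ with
\begin{equation}\label{eq:RL}
  \log|R_L(b)|\le-cLh(R_L),\qquad1\le h(R_L)\le Cc_0L .
\end{equation}

If $R,R'\in\Z[X]$ are coprime and non-constant, then
\[
  1\le|\mathrm{Res}(R,R')|\le\max\{|R(b)|,|R'(b)|\}\,e^{Ch(R)h(R')}.
\]
To see this, use column operations to replace the last column of the Sylvester matrix by the numbers $b^jR(b)$ and $b^jR'(b)$, expand along it, and apply Hadamard's inequality. For small $c_0$, comparison with \eqref{eq:RL} shows that $R_L=\pm R_{L+1}$ whenever both $L$ and $L+1$ are large and resonant. So if all integers in $[L_0,L_1]$ are resonant, a single polynomial $R$ satisfies $t(R)\le L_0$ and $|R(b)|\le e^{-cL_1}$. Hence $cL_1\le C_\eps e^{\eps L_0}$, and we conclude by taking $\eps=\rho/2$.
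\end{proof}

\section{Proof of the main result}

\subsection{Few polynomial perturbations are biased}
We say that $V\in C^{d+1}(I)$ is \emph{$(d,\iota)$-tame} if $|V'|\le\iota$ on $I$ and
\[
  |J|^{d+1}\sup_I|V^{(d+1)}|\le\iota\qquad\text{for every interval $J\subset I$ on which }|V|\le1 .
\]
The main example, and the only one needed for transcendental bases, is a polynomial of degree at most $d$ with $|V'|\le\iota$.

\begin{proposition}\label{prop:poly}
For every $d\ge1$ there are $\sigma,\iota,\eta>0$ such that the following holds for every $\sigma$-packet and all large enough $L$. Let $\GG$ be a family of admissible $\eta$-biased functions on an interval $I$ of length $2^L$. Suppose that the difference $V$ of any two distinct members of $\GG$ is $(d,\iota)$-tame and satisfies $\sup_I|V|>1$. Then $\#\GG\le2^{(1-\tau/2)L}$.
\end{proposition}

\begin{proof}
Put $\eps=\tau^2/(300(d+1)^2)$. Choose $q=2^s$ so large that
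\[
  s\ge10/\tau,\qquad CM_s\le q^{\tau+\eps},\qquad 2d+5\le q^{\tau/4},\qquad(d+1)^2d^d\le q,
\]
where $C$ is the constant of Lemma \ref{lem:count}(1). Put $A=q^{d+1}$ and $\theta=1/(2A)$. We then choose $\delta,\iota>0$ small in terms of $q$ and $d$. Next we choose an integer $u$ and $\sigma>0$ with $C_0(\sigma+q^{-u})\le\delta$. Finally we choose $\eta\le\tau/20$ small in terms of all these.

Divide $I$ repeatedly into $q$ equal parts, $\ell=\lfloor L/s\rfloor$ times. This gives a tree of intervals whose leaves have length in $[1,q)$. Suppose that $V$ is tame and that $|V|\le1$ on some child of an interval $K$ of the tree. Then $V$ differs on $K$ from its Taylor polynomial of degree $d$ by a function $E$ with $|E|+|K||E'|\le2A\iota$. For small $\iota$, Lagrange interpolation therefore gives
\begin{equation}\label{eq:lagrange}
  \sup_K|V-v|+|K|\sup_K|V'|\le A\max_{0\le j\le d}|V(t_j)-v|+\theta/4
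\end{equation}
for every $v\in\R$ and all points $t_0,\dots,t_d\in K$ with mutual distances at least $|K|/(qd)$.

Fix $F\in\GG$ and abbreviate $N(J)=N(F,J)$. An interval $K$ of generation at most $\ell-u$ is \emph{coherent} for $F$ if
\[
  \sum_JN(J)\le(1+\delta)N(K),
\]
where $J$ runs over the descendants of $K$ that lie $u$ generations below it. An interval $K$ is \emph{spread} for $F$ if $N(K)>0$ and at least $2d+5$ of its children each carry a proportion at least $q^{-2}$ of the sum of $N$ over all its children. An interval is \emph{near} if it meets $\{|F|\le2^{3\eta L}\}$. A leaf is \emph{good} for $F$ if it is near and all but at most $9\eps L/(\tau s)$ of its proper ancestors are coherent and spread.

\medskip\noindent\emph{Step 1: every $F\in\GG$ has at least $c2^{(\tau-\eta)L}$ good leaves.}
Descend at random from $I$ to a leaf as follows. From an interval of generation at most $\ell-u$ which is not coherent, \emph{jump} to a descendant $u$ generations below. From any other interval, \emph{step} to a child. In both cases choose the next interval $J$ with probability proportional to $N(J)$. A leaf $X$ determines the trajectory leading to it. Let $a(X)$ be the number of jumps on this trajectory, and $a'(X)$ the number of steps taken from intervals that are not spread. By subadditivity,
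\begin{equation}\label{eq:prob}
  \PP(X)\le(1+\delta)^{-a(X)}\frac{N(X)}{N(I)}\le C2^{-(\tau-\eta)L}.
\end{equation}
By \eqref{eq:trivial} and Lemma \ref{lem:count}(2), the sum of $N(X)$ over all leaves is at most $2^{(\tau+\eta)L}$, and the sum over leaves that are not near is at most $2^{(\tau-2\eta)L}$. In particular, the expectation of $(1+\delta)^a$ is at most $2^{2\eta L}$. So, outside an event of probability $2\cdot2^{-\eta L}$, the leaf is near and $a\le3\eta L/\log_2(1+\delta)$.

To bound $a'$, put $n_j=q^{\tau+\eps}$ if the intervals $J$ of generation $j$ satisfy $|J|^\alpha\ge2^{3\eta L}$, and $n_j=q^{1+\tau+\eps}$ otherwise. By Lemma \ref{lem:count}(1), an interval of generation $j-1$ has at most $n_j$ near children. Consider one move, and sum the square roots of its transition probabilities over the near destinations. By the Cauchy--Schwarz inequality, this sum is at most the product of $n_j^{1/2}$ over the generations entered or skipped. For a step from an interval that is not spread, the sum is at most $(2d+4)+q\cdot q^{-1}\le q^{-\tau/4}n_j^{1/2}$. Ancestors of near intervals are near, so induction up the tree gives
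\[
  \sum_{X\text{ near}}\PP(X)^{1/2}q^{\tau a'(X)/4}\le\prod_{j=1}^\ell n_j^{1/2}\le C2^{(\tau+\eps+3\eta/\alpha)L/2}.
\]
Together with \eqref{eq:prob}, this yields $\sum_{X\text{ near}}\PP(X)q^{\tau a'(X)/4}\le2^{\eps L}$ for small $\eta$. Thus the near leaves with $a'>8\eps L/(\tau s)$ have probability at most $2^{-\eps L}$.

At most $ua+u+a'$ proper ancestors of the random leaf fail to be coherent and spread. If $\eta$ is small and $L$ is large, the leaf is therefore good with probability at least $\frac12$. The claim follows from \eqref{eq:prob}.

\medskip\noindent\emph{Step 2: let $F,\tilde F\in\GG$ and $V=\tilde F-F$. If $K$ is coherent and spread for both functions, and $|V|\le\theta$ on a child of $K$, then $|K|\sup_K|V'|\le\theta/2$.}
Applying \eqref{eq:lagrange} with $v=0$ and with points in that child, we find that $|V|\le1$ and $|K||V'|\le1$ on $K$. Let $J$ run over the descendants $u$ generations below $K$, and pick points $t_J\in J$. Lemma \ref{lem:perturb} gives
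\begin{equation}\label{eq:compare}
  \|G_{\tilde F,J}-e^{-i\zeta V(t_J)}G_{F,J}\|\le\delta N(J),\qquad|N(\tilde F,J)-N(J)|\le\delta N(J).
\end{equation}
Choose an interval $K_1\subset K$ and a unit vector $\mathbf e$ with $G_{F,K_1}=N(K)\mathbf e$. The numbers $x_J=N(J)-\re\langle G_{F,J\cap K_1},\mathbf e\rangle$ are non-negative, and their sum is at most $\delta N(K)$ by coherence. Since $\|G_{F,J\cap K_1}-N(J)\mathbf e\|^2\le2N(J)x_J$, the Cauchy--Schwarz inequality gives
\[
  \sum_J\|G_{F,J\cap K_1}-N(J)\mathbf e\|\le2\sqrt\delta\,N(K).
\]
Define $\tilde K_1$ and $\tilde{\mathbf e}$ in the same way for $\tilde F$. Let $\sum^*$ denote the sum over those $J$ whose interior contains no endpoint of $K_1$ or $\tilde K_1$. For such $J$ the vector $G_{F,J\cap K_1}$ is $G_{F,J}$ or $0$. In both cases $\|G_{F,J}-N(J)\mathbf e\|\le2\|G_{F,J\cap K_1}-N(J)\mathbf e\|$. The same applies to $\tilde F$, and with \eqref{eq:compare} we obtain
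\[
  \sideset{}{^*}\sum_JN(J)\,\|e^{-i\zeta V(t_J)}\mathbf e-\tilde{\mathbf e}\|\le C\sqrt\delta\,N(K),
\]
where $C$ is absolute.

As $K$ is spread, it has $2d+1$ children $K'$ which satisfy $N(K')\ge q^{-2}N(K)$ and contain none of the four endpoints in their interior. By subadditivity, each of them contains a point $t_J$ with $\|e^{-i\zeta V(t_J)}\mathbf e-\tilde{\mathbf e}\|\le Cq^2\sqrt\delta$. Using every other one of these children, we get points $t_0,\dots,t_d$ at mutual distances at least $|K|/q$ such that
\[
  |e^{-i\zeta V(t_j)}-e^{-i\zeta V(t_0)}|\le2Cq^2\sqrt\delta .
\]
Since $|V|\le1$ and $\frac14\le|\zeta|\le1$, it follows that $|V(t_j)-V(t_0)|\le\theta/(4A)$ if $\delta$ is small. Now apply \eqref{eq:lagrange} with $v=V(t_0)$.

\medskip\noindent\emph{Step 3: counting.}
Fix a leaf $X$ and a point $x\in X$, and consider the members of $\GG$ for which $X$ is good. They satisfy $|F(x)|\le C2^{3\eta L}$. Sort them into classes according to the value of $F(x)$ up to $\theta/4$, and according to which ancestors of $X$ are coherent and spread. There are at most $C2^{3\eta L+\ell}$ classes. If $\iota\le\theta/(4q)$, two functions in the same class differ by at most $\theta/2$ on $X$.

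We go up through the ancestors $K$ of $X$, refining the classes so that two functions in the same class differ by at most $\theta$ on $K$. Suppose that this holds on the child of $K$ containing $X$. If $K$ is coherent and spread for the class, then Step 2 and the bound on $X$ show that no refinement is needed. Otherwise, \eqref{eq:lagrange} shows that the functions in the class differ by at most one on $K$. We then sort them according to their values, up to $\theta/(2A)$, at $d+1$ equally spaced points of $K$. This produces at most $(9A^2)^{d+1}\le q^{3(d+1)^2}$ subclasses, and they have the required property by \eqref{eq:lagrange}.

When we reach $I$, every class is a singleton, because $\theta<1$. So $X$ is good for at most
\[
  C2^{3\eta L+\ell}\,q^{27(d+1)^2\eps L/(\tau s)}\le C2^{(3\eta+\tau/5)L}
\]
members of $\GG$. There are at most $2^L$ leaves, so Step 1 gives $\#\GG\le C2^{(1-4\tau/5+4\eta)L}$. This is at most $2^{(1-\tau/2)L}$ for large $L$.
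\end{proof}

\subsection{Few phase vectors are biased}
The next proposition holds for every $b>1$. It recovers about $\sqrt L$ coefficients of a biased function at a time, at the cost of far fewer than $\sqrt L$ applications of Proposition \ref{prop:poly}.

\begin{proposition}\label{prop:phases}
For every $\eps>0$ there are $\sigma,\eta>0$ such that the following holds for every $\sigma$-packet, all large enough $L$, and every $\Lambda$. The functions in $\MM(\Lambda)$ which are $\eta$-biased on $I=[0,2^L]$ can be divided into at most $2^{\eps L^2}$ classes, so that the coefficients of two functions in the same class satisfy
\[
  |z_\lambda-\tilde z_\lambda|\le2^{-\alpha L/4}\qquad\text{for all }\lambda\in\Lambda\cap[2^{L/4},2^{L/2}].
\]
\end{proposition}

\begin{proof}
In this proof, a constant $C$ in an exponent depends only on $\alpha$ and $b$. Let $\gamma$ be the reciprocal of a large integer, and put
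\[
  \beta=\gamma^5,\qquad d=3/\beta,\qquad h=\lceil\gamma^2\sqrt L\rceil,\qquad S=\lceil\gamma h\rceil .
\]
Let $\sigma,\iota,\eta_0$ be given by Proposition \ref{prop:poly} for this $d$, and let $\eta$ be small in terms of $\gamma$ and $\eta_0$. For large $L$ we have $CM_j\le2^{\tau j+\eta L}$ for all $j\le L$.

The \emph{stages} are the integers $m\in\{m_0,m_0+h,m_0+2h,\dots\}$ less than $L/2$, where $m_0=\lceil\gamma L\rceil$. For a stage $m$, let $m'$ be the largest multiple of $\lfloor\beta L\rfloor$ not exceeding $m-\beta L$. Then $m'\ge m-2\beta L\ge\gamma L/2$, and $m'$ takes at most $1/\beta$ values. The stage $m$ is \emph{rich} for $F$ if there are a dyadic interval $K\subset I$ of length $2^{m-h/\gamma}$ and dyadic intervals $J_1,\dots,J_S\subset K$ of length $2^{m'}$ such that
\begin{equation}\label{eq:rich}
  \dist(J_j,J_k)\ge2^{-h}|K|\quad(j\ne k),\qquad N(F,J_j)\ge2^{\tau m'-3\eta L}.
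\end{equation}

\medskip\noindent\emph{Step 1: if $F$ is $\eta$-biased on $I$, then at most $\gamma L/h$ stages are not rich for $F$.}
Fix a value of $m'$. Let $\JJ$ consist of the dyadic intervals $J\subset I$ of length $2^{m'}$ which meet $\{|F|\le2^{\alpha m'}\}$ and satisfy $N(F,J)\ge2^{\tau m'-3\eta L}$. By Lemma \ref{lem:count} and \eqref{eq:trivial}, the sum of $N(F,J)$ over the other dyadic intervals of this length is at most
\[
  C2^{-\alpha m'}M_L+CM_{L-m'}2^{\tau m'-3\eta L}\le\tfrac12\,2^{(\tau-\eta)L}.
\]
Each $J\in\JJ$ has $N(F,J)\le2^{\tau m'+\eta L}$, so $\#\JJ\ge2^{\tau(L-m')-3\eta L}$.

For $m'\le j\le L$, let $\nu(j)$ be the number of dyadic intervals of length $2^j$ that contain a member of $\JJ$. Lemma \ref{lem:count}(1) gives $\nu(j-h)/\nu(j)\le CM_h\le2^{(\tau+\eta)h}$. If a stage $m$ with the given $m'$ is not rich, then at $j=m-h/\gamma$ this ratio is less than $2S\le2^{\tau h/2}$. Indeed, otherwise some $K$ would contain $2S$ of the intervals counted by $\nu(j-h)$, and using every other one of them would give \eqref{eq:rich}.

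Suppose that there are $w$ such stages. The corresponding values of $j$ lie in one progression of step $h$. Multiply the ratios along this progression, using the trivial bound $2^h$ at the two ends of $[m',L]$. This gives
\[
  \tau(L-m')-3\eta L\le(\tau+\eta)(L-m')-\tau wh/2+2h .
\]
Hence $w\le10\eta L/(\tau h)$. Summing over $m'$ proves the claim, provided that $\eta\le\gamma\beta\tau/10$.

\medskip
Say that two functions \emph{agree up to $m$} if $\lambda^\alpha|z_\lambda-\tilde z_\lambda|\le2^{-\gamma L}$ for all $\lambda\le2^m$.

\medskip\noindent\emph{Step 2: a class of functions which pairwise agree up to $m$, and for which $m$ is rich, can be divided into $2^{C\gamma hL}$ classes whose members pairwise agree up to $m+h$.}
First sort the functions according to the intervals $K,J_1,\dots,J_S$. There are at most $2^{SL}$ possibilities. Write $F=F_{\le}+F_{>}$, where $F_\le$ is the sum of the terms of \eqref{eq:F} with $\lambda\le2^m$. The functions $F_\le$ in our class differ uniformly by at most $CL2^{-\gamma L}$; fix one of them and call it $F_*$. We also have
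\begin{equation}\label{eq:deriv}
  |F_>^{(j)}|\le C2^{m(\alpha-j)}\qquad(j\ge1),
\end{equation}
with $C$ independent of $j$.

Let $J$ be one of $J_1,\dots,J_S$, and let $P_F$ be the Taylor polynomial of degree $d$ of $F_>$ at an endpoint of $J$. By \eqref{eq:deriv} and the choice of $d$, we have $|F_>-P_F|\le2^{-L}$ and $|P_F'|\le\iota/2$ on $J$. So $F_*+P_F$ is admissible on $J$. By \eqref{eq:trivial},
\[
  N(F_*+P_F,J)\ge2^{\tau m'-3\eta L}-CL2^{-\gamma L}M_{m'}\ge|J|^{\tau-\eta_0}.
\]
Apply Proposition \ref{prop:poly} to a maximal family of the functions $F_*+P_F$ with pairwise uniform distances greater than one on $J$. It shows that the polynomials $P_F$ fall into at most $2^L$ sets of diameter at most two on $J$. Doing this for each $J$ leaves at most $2^{2SL}$ classes in total. For $F,\tilde F$ in one of them, the function $V=F_>-\tilde F_>$ satisfies $|V|\le3$ on $J_1\cup\dots\cup J_S$. We claim that this forces
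\begin{equation}\label{eq:claim}
  \lambda^\alpha|z_\lambda-\tilde z_\lambda|\le2^{C\gamma L}\qquad(2^m<\lambda\le2^{m+h}).
\end{equation}
There are at most $Ch$ such wavelengths. So, given \eqref{eq:claim}, a further division into $2^{C\gamma hL}$ classes completes Step 2, since $S\le2\gamma h$.

To prove \eqref{eq:claim}, take $r=\gamma^{-4}$ equally spaced nodes in each $J_j$. The total number $R=rS$ of nodes lies between $\gamma^{-1}\sqrt L$ and $2\gamma^{-1}\sqrt L$. Let $t_0$ be the left endpoint of $K$. By \eqref{eq:deriv}, the Taylor polynomial of degree $R-1$ of $V$ at $t_0$ differs from $V$ on $K$ by at most $C2^{\alpha m-Rh/\gamma}\le C2^{-L/2}$. Hence it is bounded by $4$ at the nodes. Rescale $K$ to $[0,1]$. The product of the distances from one node to all the others is then at least
\[
  (2^{-2\beta L}/r)^r\,2^{-hR}\ge2^{-C\gamma L}.
\]
By Lagrange's formula, the coefficients of the rescaled polynomial are at most $4R2^R2^{C\gamma L}$. In other words, $|K|^j|V^{(j)}(t_0)|\le j!\,2^{C\gamma L}$ for $j<R$. Put $n=\lceil\sqrt{L/\log_2b}\,\rceil+1$. For small $\gamma$ we have $3n<R$. Since $2^m=2^{h/\gamma}|K|$ and $nh/\gamma\le C\gamma L$, it follows that
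\begin{equation}\label{eq:jet}
  2^{mj}|V^{(j)}(t_0)|\le2^{C\gamma L}\qquad(1\le j\le3n).
\end{equation}

List the wavelengths greater than $2^m$ in increasing order as $2^m/\omega_0,2^m/\omega_1,\dots$, so that $\omega_l=\omega_0b^{-l}<b^{-l}$. For $j\ge1$,
\[
  2^{mj}V^{(j)}(t_0)=\tfrac12\sum_{l\ge0}\bigl(w_l(i\omega_l)^j+\overline{w_l}(-i\omega_l)^j\bigr),
\]
where $|w_l|$ is the left-hand side of \eqref{eq:claim} for $\lambda=2^m/\omega_l$. In particular, $|w_l|\le2^{1+\alpha m}/\omega_l$. Fix $k$ with $\omega_k\ge2^{-h}$, and note that $k<n$ if $\gamma$ is small. The polynomial
\[
  p(X)=X^n(X+i\omega_k)\prod_{l<n,\ l\ne k}(X^2+\omega_l^2)
\]
has degree at most $3n$, and the moduli of its coefficients sum to at most $2^n$. It vanishes at all the points $\pm i\omega_l$ with $l<n$, except at $i\omega_k$. Since $|\omega_l^2-\omega_k^2|\ge(1-b^{-2})\omega_k^2$ for $l\ne k$, we have $|p(i\omega_k)|\ge(c\omega_k)^{3n}\ge2^{-C\gamma L}$. For $l\ge n$ we have $|p(\pm i\omega_l)|\le2\omega_l^n$, and
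\[
  \sum_{l\ge n}|w_l|\omega_l^n\le C2^{\alpha m}b^{-n(n-1)}\le C .
\]
Taking the linear combination of the numbers $2^{mj}V^{(j)}(t_0)$ with the coefficients of $p$, and using \eqref{eq:jet}, we obtain $|w_k||p(i\omega_k)|\le2^{C\gamma L}$. This proves \eqref{eq:claim}.

\medskip\noindent\emph{Step 3: counting.}
Sort the biased functions according to their set of rich stages, which gives at most $2^L$ classes. Agreement up to $m_0$ is a non-trivial condition for at most $C\gamma L$ wavelengths, so it can be arranged by dividing each class into $2^{C\gamma L^2}$ parts. Now go through the stages in increasing order. At a rich stage, use Step 2. At any other stage, sort directly according to the at most $Ch$ new coefficients, which multiplies the number of classes by at most $2^{ChL}$. There are at most $L/h$ stages, so by Step 1 we end with at most $2^{C\gamma L^2}$ classes. Functions in the same class agree up to $L/2$, which implies the stated bound on the coefficients. It remains to choose $\gamma$ with $C\gamma\le\eps$.
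\end{proof}

\subsection{Rational bases}
For a rational base, the translates of a single biased function would already contradict Proposition \ref{prop:poly}.

\begin{proposition}\label{prop:rational}
If $b$ is rational, there are $\sigma,\eta>0$ such that, for every $\sigma$-packet and all large enough $L$, no $F\in\MM$ is $\eta$-biased on $[0,2^L]$.
\end{proposition}

\begin{proof}
Write $b=p/p'$ in lowest terms. Choose $d\ge2$ with $2\sum_{l\ge1}b^{-l(d-1-\alpha)}\le1/p$, and let $\sigma,\iota,\eta_0$ be given by Proposition \ref{prop:poly}. Let $\gamma>0$ be small and $\eta=\frac13\min\{\eta_0,\alpha\gamma\}$. Suppose that $F$ is $\eta$-biased on $[0,2^L]$.

Let $\tilde F$ be obtained by deleting from \eqref{eq:F} the terms with $\lambda<2^{-\gamma L}$, so that $|F-\tilde F|\le C2^{-\alpha\gamma L}$. Denote the remaining wavelengths by $\lambda_k=\lambda_0b^k$, $k\ge0$. Let $k_1$ be the least index with $\lambda_{k_1}\ge2^{\gamma L}$, and put $T=2\pi\lambda_0p^{k_1}$. If $\gamma$ is small, then $T\le2^{\tau L/4}$. Consider the translates $\tilde F(\cdot-x)$ with $x\in T\Z\cap[0,2^L]$. There are at least $2^{(1-\tau/4)L}$ of them, and by \eqref{eq:trivial} they are admissible and $\eta_0$-biased on $I=[0,2^{L+1}]$. We reach a contradiction by showing that their differences satisfy the hypotheses of Proposition \ref{prop:poly}.

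Let $V$ be the difference of the translates by $x\ne x'$, and write $x-x'=2\pi\lambda_0a$ with $a\in\Z$. Let $k>k_1$ be the least index with $p^k\nmid a$, and put $\lambda=\lambda_k$. Then $2^{\gamma L}\le\lambda\le b\lambda_0|a|\le b2^L$. The terms of wavelength less than $\lambda$ cancel in $V$, whereas $(x-x')/(2\pi\lambda)\in p^{-1}\Z\setminus\Z$. Consequently, for $j\ge1$,
\[
  \bigl|\lambda^{j-\alpha}V^{(j)}(t)-\re(wi^je^{it/\lambda})\bigr|\le2\sum_{l\ge1}b^{-l(j-\alpha)},\qquad\text{where }4/p\le|w|\le2 .
\]
Thus $|V^{(j)}|\le C\lambda^{\alpha-j}$, and in particular $|V'|\le\iota$. Moreover, at every point we have $|V^{(j)}|\ge\lambda^{\alpha-j}/p$ for $j=d-1$ or $j=d$.

Suppose that $|V|\le1$ on an interval of length $\rho\lambda$ with $\rho\le1$. Taylor's formula and the equivalence of norms on polynomials of degree $d$ give $\lambda^\alpha\rho^d\le C(1+\lambda^\alpha\rho^{d+1})$. If $\rho$ is at most a small constant $\rho_0$, this implies $\lambda^\alpha\rho^d\le C$. For large $L$ the value $\rho=\rho_0$ is impossible, and hence so is any longer interval. Therefore every interval $J$ on which $|V|\le1$ satisfies
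\[
  |J|\le C\lambda^{1-\alpha/d}<|I|,\qquad|J|^{d+1}\sup|V^{(d+1)}|\le C\lambda^{-\alpha/d}\le\iota .
\]
So $V$ is tame and $\sup_I|V|>1$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:final}
If $b$ has subexponential type, fix $c_0$ as in Lemma \ref{lem:dioph} and call the non-resonant integers \emph{suitable}. If $b$ is rational, put $c_0=1$ and call all positive integers suitable. In both cases write $L^*=\lfloor c_0L^2\rfloor$.

Fix an even real Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-\frac12,\frac12]$ and $\hat\varphi=0$ outside $[-1,1]$. Put $\Psi(v)=\varphi(v)-2^{-\alpha}\varphi(2^{-\alpha}v)$. Then $\Psi$ is even and $\hat\Psi$ is supported in $\{\frac14\le|\xi|\le1\}$.

\begin{proposition}\label{prop:gain}
There are $\eta,C>0$ such that for all large suitable $L$, all $n\ge L^*$, and all $F\in\MM_n$,
\[
  \biggl|\int_0^{2^n}\Psi(F(t))\dd t\biggr|\le C\sum_{m\in\{L,L^*\}}2^{(\tau-\eta)m}M_{n-m}.
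\]
\end{proposition}

\begin{proof}
Take $\sigma$ and $\eta$ from Proposition \ref{prop:rational} if $b$ is rational, and from Proposition \ref{prop:phases} with $\eps=\tau c_0/4$ otherwise. We may assume that $\eta\le\frac14\min\{\alpha,\tau\}$. By a partition of unity, $\Psi$ is a finite sum of $\sigma$-packets. By Lemma \ref{lem:perturb}, it suffices to bound $N(F,[0,2^n])$ for each of them.

Write $F=F_0+g$ with $F_0\in\MM(\Lambda)$ and $\Lip(g)\le2^{(\alpha-1)n}$. For a dyadic interval $J=[x,x+2^L]$, put $F_J=F_0(x+\cdot)+g(x)\in\MM(\Lambda)$. On $[0,2^L]$ this function differs from $F(x+\cdot)$ by at most $2^{L-(1-\alpha)n}\le2^{-L}$. Call $J$ \emph{bad} if $F_J$ is $\eta$-biased on $[0,2^L]$. If $J$ is not bad, then $N(F,J)\le C2^{(\tau-\eta)L}$ by \eqref{eq:trivial}.

We claim that an interval of length $2^{L^*}$ contains at most $2^{\tau L^*/2}$ bad intervals. For rational $b$ there are none. Otherwise, if the claim failed, two bad intervals with left endpoints $x\ne x'$ and $|x-x'|\le2^{L^*}$ would give functions in the same class of Proposition \ref{prop:phases}. Then
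\[
  |e^{i(x-x')/\lambda}-1|\le2^{-\alpha L/4}\qquad\text{for all }\lambda\in\Lambda\cap[2^{L/4},2^{L/2}].
\]
Let $\lambda_*$ be the largest of these wavelengths. The number $y=|x-x'|/(2\pi\lambda_*)$ lies in $[1,2^{c_0L^2}]$ and satisfies \eqref{eq:resonant}. This is impossible, as $L$ is not resonant.

Now sum $N(F,J)$ over the dyadic intervals $J\subset[0,2^n]$ of length $2^L$, using Lemma \ref{lem:count} and \eqref{eq:trivial}. The intervals that miss $\{|F|\le2^{\alpha L}\}$ contribute at most
\[
  C2^{-\alpha L}M_n\le C2^{-\alpha L}M_LM_{n-L}\le C2^{(\tau-\eta)L}M_{n-L}.
\]
At most $CM_{n-L}$ intervals remain, so those which are not bad contribute at most $C2^{(\tau-\eta)L}M_{n-L}$. The remaining bad intervals lie in at most $CM_{n-L^*}$ dyadic intervals of length $2^{L^*}$. They contribute at most $CM_{n-L^*}2^{\tau L^*/2}2^L\le C2^{(\tau-\eta)L^*}M_{n-L^*}$.
\end{proof}

\begin{proposition}\label{prop:density}
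For $F\in\MM_0$, the measures $\mu_F=F_*(\LL^1|_{[0,1]})$ have continuous densities. These densities are uniformly bounded and have a common modulus of continuity.
\end{proposition}

\begin{proof}
Put $\varphi_n(v)=2^{\alpha n}\varphi(2^{\alpha n}v)$ and
\[
  D_n=\sup_{F\in\MM_0}\|\varphi_n*\mu_F\|_\infty,\qquad\Delta_n=\sup_{F\in\MM_0}\|(\varphi_n-\varphi_{n-1})*\mu_F\|_\infty .
\]
By rescaling, $2^{(1-\alpha)n}D_n$ is the supremum of $|\int_0^{2^n}\varphi(F)\dd t|$ over $F\in\MM_n$. The same holds for $\Delta_n$ with $\Psi$ in place of $\varphi$. Lemma \ref{lem:count}(2) gives $2^{(1-\alpha)n}D_n\le CM_n$. Conversely, take a Schwartz function $\chi\ge\mathbf 1_{[-1,1]}$ with spectrum in $[-\frac12,\frac12]$. Since $\chi=\chi*\varphi$, we get $M_n\le\|\chi\|_{L^1}2^{(1-\alpha)n}D_n$.

Hence $D_n=2^{(\kappa+o(1))n}$, where $\kappa=\tau-(1-\alpha)\ge0$. Proposition \ref{prop:gain} becomes
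\begin{equation}\label{eq:recursion}
  D_n-D_{n-1}\le\Delta_n\le C_1\sum_{m\in\{L,L^*\}}2^{(\kappa-\eta)m}D_{n-m}
\end{equation}
for all large suitable $L$ and all $n\ge L^*$.

Suppose that $\kappa>0$. Fix a large suitable $L$ with $2^{-\kappa}+2C_12^{-\eta L}<1$. By continuity, some $\kappa'<\kappa$ satisfies
\[
  2^{-\kappa'}+C_1\sum_{m\in\{L,L^*\}}2^{(\kappa-\kappa'-\eta)m}\le1 .
\]
Induction in \eqref{eq:recursion} then gives $D_n\le C2^{\kappa'n}$, a contradiction. So $\kappa=0$.

Apply Lemma \ref{lem:dioph} with $L_0=\lceil(2/\eta)\log_2n\rceil$ and a small fixed $\rho$. For every large $n$ it provides a suitable $L$ with $L_0\le L\le n^{1/3}$; for rational $b$ this is trivial. With this $L$, \eqref{eq:recursion} gives $\Delta_n\le Cn^{-2}\max_{j<n}D_j$. Since $\sum n^{-2}<\infty$, the sequence $D_n$ is bounded, and so $\Delta_n\le Cn^{-2}$.

Thus $\varphi_n*\mu_F$ converges uniformly, at a rate independent of $F$, and its limit is the density of $\mu_F$. For each $n$, the functions $\varphi_n*\mu_F$ have Lipschitz constant at most $\|\varphi_n'\|_\infty$. This gives the common modulus of continuity.
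\end{proof}

The remaining deductions are standard; compare \cite{GH} and \cite{SY}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $(2\pi)^{-\alpha}W$ differs from a member of $\MM$ by a function with Lipschitz constant at most $C$. Hence there is $r_0>0$ such that, for every interval $I=[x,x+r]\subset[0,1]$ with $r\le r_0$, the function
\begin{equation}\label{eq:zoom}
  t\mapsto(2\pi r)^{-\alpha}f(x+rt)
\end{equation}
agrees on $[0,1]$ with a member of $\MM_0$. By Proposition \ref{prop:density}, $\varrho_f(\cdot,I)$ exists, is continuous, and is at most $C|I|^{1-\alpha}$. Longer intervals are handled by subdivision. Since $\varrho_f(y,I)$ is additive in $I$, the same bound gives joint continuity. This proves \eqref{it:1}.

For each $y$, the function $x\mapsto\varrho_f(y,[0,x])$ is the distribution function of a measure on $[0,1]$. This measure is carried by $f^{-1}(\{y\})$ and gives mass at most $C|I|^{1-\alpha}$ to each interval $I$. The mass distribution principle yields the lower bound in \eqref{it:2}. On the other hand, $|f-y|\le Cr^\alpha$ on every dyadic interval of length $r$ that meets $f^{-1}(\{y\})$. The number of such intervals is therefore at most
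\[
  r^{-1}\int_{|v-y|\le Cr^\alpha}\varrho_f(v,[0,1])\dd v .
\]
Boundedness of $\varrho_f$ gives the covering estimate in \eqref{it:2}, and continuity gives the upper bound for the Hausdorff measure.

For \eqref{it:3}, let $Z=\{y\in f([0,1]):\varrho_f(y,[0,1])=0\}$, which is compact. Let $y\in Z$, and let $I\subset[0,1]$ be an interval of length $r\le r_0$ on which $f$ takes the value $y$. The occupation density of \eqref{eq:zoom} has integral one and is supported in an interval of length $C$. It therefore reaches $1/C$, and by equicontinuity it is positive on an interval of length $c$. So $[y-Cr^\alpha,y+Cr^\alpha]$ contains an interval of length $cr^\alpha$ disjoint from $Z$. Thus $Z$ is uniformly porous, and $\udimm Z<1$; see \cite{Luukkainen}. Now \eqref{it:3} follows from \eqref{it:2}.

Finally, lift $\LL^1|_{[0,1]}$ to the graph of $f$. By \eqref{it:1}, the lifted measure gives mass at most $Cr\cdot r^{1-\alpha}$ to a square of side $r$. Hence $\HH^{2-\alpha}(\graph(f))>0$. Since $f$ is $\alpha$-H\"older, the graph can be covered by $Cr^{\alpha-2}$ such squares, so the measure is finite. This proves \eqref{it:4}.
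\end{proof}

\section{Discussion and an open question}\label{sec:discussion}

Propositions \ref{prop:poly} and \ref{prop:phases} hold for every real base. Arithmetic enters only when we pass from few biased shapes to few biased pieces of a given graph. For a base of subexponential type, shapes take a very long time to recur. For a rational base they recur quickly, but the recurring pieces differ by a smooth function.

An algebraic irrational base can fall between these cases. If $b$ is a Pisot unit, then shapes recur after exponential time, so Proposition \ref{prop:phases} is of no help. At the same time, the phase differences of two recurring pieces decay only like powers of the conjugates of $b$, so the difference of the pieces may be merely H\"older continuous. Such a function could be almost constant on a level set without being almost constant on the interval, and we have no substitute for \eqref{eq:lagrange}. A transcendental base that is not of subexponential type imitates an algebraic one over ranges of scales too long for \eqref{eq:recursion} to bridge.

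For the bases of subexponential type, the proof of Proposition \ref{prop:density} gives $\Delta_n=O(n^{-A})$ for every $A$, on replacing $2/\eta$ by $A/\eta$. So the local time has modulus of continuity $O((\log\frac1r)^{-A})$ for every $A$. A gain of $2^{-\eta L}$ uses up about $L^2$ scales, so the method does not give H\"older continuity for these bases.

\begin{question}
Does the conclusion of Theorem \ref{thm:main} hold for every real $b>1$? Is the local time always H\"older continuous?
\end{question}

\end{document}
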